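\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{plain}
\newtheorem*{introgrope}{Theorem~\ref{thm:grope}}
\newtheorem*{introcor}{Corollary~\ref{cor:filtration}}
\newtheorem*{introderiv}{Theorem~\ref{thm:deriv}}
\newtheorem*{introall}{Theorem~\ref{thm:all}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Derivatives of Knots and Gropes of Height Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every algebraically slice knot bounds a grope of height $3$ in the $4$-ball. Thus the terms of heights $2.5$ and $3$ in the grope filtration of the knot concordance group coincide. The height is best possible. The grope is built from a derivative of a concordant knot: we show that every algebraically slice knot is concordant to a knot with a derivative whose Arf invariants, and whose Milnor invariants of length at most four, all vanish. If concordances in homology cobordisms are allowed, then four may be replaced by any integer.
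\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A knot in $S^3$ is \textbf{slice} if it bounds an embedded disk in $B^4$. It is \textbf{algebraically slice} if its Seifert form vanishes on a summand of half rank. Levine showed in the 1960's that the first condition implies the second, and that in high dimensions they are equivalent \cite{Le1}. In the 1970's Casson and Gordon showed that for classical knots they are not \cite{CG}. So one would like to know how close to a disk an algebraically slice knot is guaranteed to come.

Cochran, Orr and Teichner made this question precise using \textbf{gropes}. These are $2$-complexes built from layers of surfaces, and they approximate a disk more closely as their height increases. The knots that bound an embedded grope of height $h\in\frac12\Z$ in $B^4$ form a subgroup $\mathcal{G}_h$ of the concordance group $\mathcal{C}$. The beginning of this filtration is described by the following result.

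\begin{thm}[{Cochran-Orr-Teichner \cite[Theorems 1.1, 8.11, 9.11]{COT}}]\label{thm:COT}
A knot is algebraically slice if and only if it bounds a grope of height $2.5$. If a knot bounds a grope of height $3.5$ then its Casson-Gordon invariants vanish.
\end{thm}

The quotients $\mathcal{G}_n/\mathcal{G}_{n.5}$ are known to be large \cite{CT,Ho}. Theorem~\ref{thm:COT} leaves undecided the first of the remaining steps.

\textbf{Question}: Does every algebraically slice knot bound a grope of height $3$?

We show that the answer is yes.

\begin{introgrope}
Every algebraically slice knot bounds a smoothly embedded, framed grope of height $3$ in $B^4$.
\end{introgrope}

\begin{introcor}
$\mathcal{G}_3=\mathcal{G}_{2.5}$, and $\mathcal{C}/\mathcal{G}_3$ is the algebraic concordance group. There are algebraically slice knots that bound no grope of height $3.5$.
\end{introcor}

Gropes give the most restrictive of the three filtrations in \cite{COT}. A knot that bounds a grope of height $h+2$ also bounds a Whitney tower of that height \cite[Corollary 2]{S1} and is $(h)$-solvable \cite[Theorem 8.11]{COT}. The earlier work closest to ours concerns these weaker conditions, and does not produce gropes. Davis, Martin, Otto and Park proved that algebraically slice knots of genus one are $(1)$-solvable, and obtained the same conclusion in higher genus under hypotheses on the Seifert matrix and on certain Milnor invariants \cite{DMOP}. Schneiderman singles out the passage from height $2.5$ to height $3$ as the first open case in raising the height of a Whitney tower \cite[Section 1.17.2]{S2}, and suggests that gropes are harder to find than towers of the same height \cite[Section 1]{S1}.

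Our approach rests on the idea, due to Cochran, Harvey and Leidy \cite{CHL}, of studying a knot through a \emph{derivative}. This is a link on a Seifert surface that represents a basis of a metabolizer. Their principle is that a question about the knot becomes a question of order one less about the derivative. Accordingly, a knot bounds a grope of height $3$ as soon as one of its derivatives bounds disjoint gropes of height $2$. The latter condition is governed by Arf invariants and by Milnor invariants of length at most four.

Unfortunately a suitable derivative need not exist. Park and Powell found an algebraically slice knot all of whose derivatives, on all Seifert surfaces, have a non-zero triple linking number \cite[Theorem C]{PP}. We show that such obstructions disappear after a concordance.

\begin{introderiv}
Every algebraically slice knot is smoothly concordant to a knot in $S^3$ that has a derivative $J$ such that all Milnor invariants of $J$ of length at most $4$ vanish and every component of $J$ has Arf invariant zero.
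\end{introderiv}

The proof has three parts. First, the Seifert form gives an endomorphism $z$ of the group spanned by the meridians of $J$. Moving $J$ by diffeomorphisms of the Seifert surface changes its first non-vanishing Milnor invariant by elements in the image of $\delta=z_*-(z-1)_*$. For triple linking numbers this operator appears in work of Park \cite{Pa} and in \cite{DMOP}. Secondly, we show that every element lies in the image of $\delta$ once the group of meridians has been suitably enlarged. This is the main algebraic point, and the enlargement will usually introduce new eigenvalues of $z$. Thirdly, each such enlargement is realized by a concordance, through a relative form of the antiderivative construction of \cite[Section 9]{CHL}.

Park and Powell ask to what extent invariants of a derivative other than signatures can show that a knot is not slice \cite[Section 1]{PP}. In Section~\ref{sec:all} we extend our method to Milnor invariants of any length, at the cost of leaving $S^3$.

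\begin{introall}
For every $n$, every algebraically slice knot is homology concordant to a knot in a homology sphere that has a derivative whose Milnor invariants of length at most $n$ vanish.
\end{introall}

\section{Notation and Background}\label{sec:notation}

All manifolds are smooth and oriented. Knots and links lie in $S^3$ unless an integral homology sphere $Y$ is specified. Two knots are \textbf{homology concordant} if they cobound an annulus in a homology cobordism. We write $M_J$ for zero-framed surgery on a link $J$. The lower central series of a group is indexed by $G_1=G$ and $G_{k+1}=[G,G_k]$.

A \textbf{grope of height $1$} is a compact connected oriented surface with one boundary circle. We allow genus zero. A \textbf{grope of height $h+1$} consists of such a surface, the \textbf{bottom stage}, with a grope of height $h$ attached to each curve of a standard symplectic basis. For height $h.5$, $h\geq2$, one attaches a grope of height $h$ to one curve of each dual pair and a grope of height $h-1$ to the other. The curves of standard symplectic bases on the top stages are the \textbf{tips}. Gropes in $B^4$ are always embedded and \textbf{framed}: a neighborhood is the product of the standard neighborhood in $\mathbb{R}^3$ with an interval. In particular a grope has disjoint parallel copies. When a new top stage is attached, the framing condition says that its relative normal Euler number is zero.

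For a torsion-free abelian group $U$, let $L_k(U)$ be the degree $k$ part of the free Lie ring on $U$, and set
$$
D_k(U)=\ker\big(U\otimes L_{k+1}(U)\xrightarrow{\ [\ ,\ ]\ }L_{k+2}(U)\big).
$$
This is a functor that commutes with direct limits. A unitrivalent tree $T$ with $k+2$ leaves labelled by elements of $U$, and with oriented vertices, gives an element $\eta(T)\in D_k(U)$. It is the sum, over all leaves, of the label of the leaf tensored with the bracket obtained by using that leaf as a root. It is multilinear in the labels. For $k$ even and $w,w'\in L_{k/2+1}(U)$, joining roots gives a bilinear expression $\eta(w,w')\in D_k(U)$. The element $\eta(w,w)$ is uniquely divisible by two. We put $\langle w\rangle=\frac12\eta(w,w)$, so that
\begin{equation}\label{eq:polar}
\langle w+w'\rangle=\langle w\rangle+\langle w'\rangle+\eta(w,w').
\end{equation}

\begin{lem}[{Levine \cite{Le2}, see also \cite[Section 1.2]{CST}}]\label{lem:generators}
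If $U$ is free abelian of finite rank then $D_k(U)$ is generated by the elements $\eta(T)$ together with, when $k$ is even, the elements $\langle w\rangle$.
\end{lem}

The same then holds for all torsion-free $U$, by passing to limits. By \eqref{eq:polar}, $D_2(U)$ is generated by the elements $\langle\omega\rangle$ with $\omega\in L_2(U)=\bigwedge^2U$. Also $D_1(U)\cong\bigwedge^3U$.

Let $J=\{J_1,\dots,J_g\}$ be a link in $Y$. Let $N=H_1(Y-J)$, with basis the meridians $m_1,\dots,m_g$, and let $F$ be the free group on the meridians. By \cite{Mi}, the Milnor invariants of $J$ of length at most $k+1$ vanish if and only if the meridians induce an isomorphism
$$
F/F_{k+1}\cong\pi_1(M_J)/\pi_1(M_J)_{k+1}.
$$
In this case the longitudes give elements $\lambda_i\in L_{k+1}(N)$. The element
$$
\mu_k(J)=\sum m_i\otimes\lambda_i\in D_k(N)
$$
is zero if and only if the invariants of length $k+2$ vanish.

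Let $\Sigma$ be a surface of genus $g$ with one boundary circle, and put $\pi=\pi_1(\Sigma)$ and $H=H_1(\Sigma)$. A \textbf{homology cylinder} is a compact $3$-manifold $C$, with boundary identified with $\partial(\Sigma\times[0,1])$, such that the two inclusions of $\Sigma$ induce the same isomorphism on homology. By Stallings' theorem they induce isomorphisms on all lower central quotients. We say that $C$ has \textbf{depth $k$} if these agree on $\pi/\pi_{k+1}$. Their difference on $\pi/\pi_{k+2}$ is then the \textbf{Johnson homomorphism} $\tau_k(C)\in D_k(H)$. A diffeomorphism of $\Sigma$ that fixes $\partial\Sigma$ and acts trivially on $H$ is regarded as a homology cylinder through its mapping cylinder. Such diffeomorphisms form the \textbf{Torelli group}. We use three facts.
\begin{itemize}
\item[(J1)] For $g\geq3$, $\tau_1$ maps the Torelli group onto $D_1(H)$ \cite{Jo}.
\item[(J2)] Suppose $\gamma$ bounds a subsurface with symplectic basis $x_1,y_1,\dots,x_r,y_r$. Then the Dehn twists $T_\gamma^{\pm1}$ have depth $2$, and their images under $\tau_2$ are the two elements $\pm\langle\sum x_i\wedge y_i\rangle$ \cite[Proposition 1.1]{Mo}.
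\item[(J3)] Every element of $D_k(H)$ is $\tau_k(C)$ for some $C$ of depth $k$ \cite{GL}.
\end{itemize}

The invariants $\mu_k$ and $\tau_k$ have a common description (see \cite{IO,GL,He}). Let $F$ be any free group of finite rank, with abelianization $N$. Let $e\in H^2(F/F_{k+1};L_{k+1}(N))$ be the class of the central extension $F/F_{k+2}$. For a closed $3$-manifold $X$ and a homomorphism $\alpha\colon\pi_1(X)\to F/F_{k+1}$, set
$$
\theta(X,\alpha)=e\cap\alpha_*[X]\in N\otimes L_{k+1}(N).
$$
A homomorphism $\beta\colon F/F_{k+1}\to F'/F'_{k+1}$ lifts to the free groups, and hence to the central extensions. So
\begin{equation}\label{eq:natural}
\theta(X,\beta\alpha)=\beta_*\theta(X,\alpha),
\end{equation}
where $\beta_*$ depends only on the map induced by $\beta$ on abelianizations. Contracting $\theta$ with $\xi\in\Hom(N,\Z)$ gives the image in $H_2(F/F_{k+1})=L_{k+1}(N)$ of a surface dual to $\alpha^*\xi$. For $M_J$ these surfaces are capped-off Seifert surfaces. For the closure $X_C=C\cup-(\Sigma\times[0,1])$ of a homology cylinder of depth $k$, they are spanned by the two copies of a curve on $\Sigma$. Hopf's formula then gives, for the natural maps to $F/F_{k+1}$ and $\pi/\pi_{k+1}$,
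\begin{equation}\label{eq:theta}
\theta(M_J)=\pm\mu_k(J),\qquad\theta(X_C)=\pm\tau_k(C).
\end{equation}
The signs depend only on conventions.

\section{Derivatives of Knots and Their Lattices}\label{sec:derivatives}

Let $K\subset Y$ bound a Seifert surface $\Sigma$ of genus $g$. A \textbf{metabolizer} is a summand $\m\subset H=H_1(\Sigma)$ of rank $g$ on which the Seifert form vanishes. Following \cite[Section 5]{CHL}, a \textbf{derivative} of $K$ is a link $J=\{J_1,\dots,J_g\}$ embedded in $\Sigma$ whose components represent a basis of a metabolizer. A knot has a derivative if and only if it is algebraically slice. The components of $J$ have zero linking numbers, and $\Sigma$ gives each of them the zero framing. The surface $\Sigma-J$ is connected and planar.

For $v\in H$ let $v^\pm$ be the two push-offs of $v$ from $\Sigma$. Define maps to $N=H_1(Y-J)$ by
$$
j_\pm(v)=\sum_i\lk(v^\pm,J_i)\,m_i,\qquad j=j_+-j_-.
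$$
Both $j_+$ and $j_-$ vanish on $\m$. Up to an overall sign, the coefficient of $m_i$ in $j(v)$ is the intersection number $v\cdot J_i$. So $j$ induces an isomorphism $H/\m\cong N$, and there is a unique endomorphism $z$ of $N$ with
\begin{equation}\label{eq:z}
j_+=z\circ j,\qquad j_-=(z-1)\circ j.
\end{equation}

\begin{defn}\label{def:lattice}
A \textbf{lattice} is a $\Z[z]$-module that is free of finite rank over $\Z$. The module $N$ above is the \textbf{lattice of the derivative} $J$. An \textbf{extension} is an inclusion of lattices $N\subset N'$ such that $N'/N$ is torsion-free. For any torsion-free $\Z[z]$-module $U$ we write
$$
\delta=z_*-(z-1)_*\colon D_k(U)\to D_k(U)
$$
for the difference of the maps induced by the endomorphisms $z$ and $z-1$. We use the same notation on the tensor powers of $U$.
\end{defn}

If $\varphi$ is in the Torelli group then $\varphi(J)$ is another derivative of $K$, representing the same basis of $\m$. We identify its lattice with $N$ by matching meridians. The maps $j_\pm$ are then unchanged.

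\begin{ex}\label{ex:seven}
Suppose the Seifert matrix of $\Sigma$ is the block sum of three copies of $\left(\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right)$, and $J$ represents the first basis vector of each block. Then $N=\Z^3$ and $z=2$. On $D_1(N)\cong\Z$ the operator $\delta$ is multiplication by $2^3-1=7$. By \cite[Theorem B]{PP}, the triple linking numbers of the derivatives on $\Sigma$ that represent this basis form exactly one residue class modulo $7$.
\end{ex}

The following result is proved in Section~\ref{sec:changing}.

\begin{thm}\label{thm:deriv}
Every algebraically slice knot is smoothly concordant to a knot in $S^3$ that has a derivative $J$ such that all Milnor invariants of $J$ of length at most $4$ vanish and every component of $J$ has Arf invariant zero.
\end{thm}

\section{Gropes from Derivatives}\label{sec:gropes}

In this section we deduce our main theorem from Theorem~\ref{thm:deriv}. We first assemble known results on links. The \textbf{order} of a unitrivalent tree is its number of trivalent vertices. We refer to \cite{S1} for Whitney towers and the trees of their intersection points.

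\begin{prop}\label{prop:heighttwo}
Suppose that all Milnor invariants of $J\subset S^3$ of length at most $4$ vanish, and that every component has Arf invariant zero. Then the components of $J$ bound disjoint gropes of height $2$ in $B^4$.
\end{prop}

\begin{proof}
Conant, Schneiderman and Teichner determined the obstructions to a zero-framed link bounding a framed Whitney tower of order $3$ \cite[Theorems 1.1, 1.4 and Section 1.3]{CST}. In order $0$ they are the linking numbers. In order $1$ they are the triple linking numbers, the Arf invariants of the components and the Sato-Levine invariants $\overline\mu(iijj)$ modulo $2$. In order $2$ they are the Milnor invariants of length $4$. Hence $J$ bounds such a tower. Its Whitney disks have order at most $3$ and its unpaired intersections have order at least $3$.

We arrange that every unpaired intersection has order exactly $3$. Suppose that $p$ lies on sheets of orders $a\leq b\leq3$ with $a+b\geq4$. The first sheet is then a Whitney disk, which pairs sheets of orders $a_1\geq a_2$ with $a_1+a_2=a-1$. By a finger move, push the second sheet off this disk across its boundary arc on the sheet of order $a_1$. This replaces $p$ by two points of order $a_1+b<a+b$. Either $b=3$, or $a=b=2$ and $a_1=1$. So the new points still have order at least $3$, and we may repeat.

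Now we use \cite[Theorem 5]{S1}. Given a choice of a leaf on the tree of each unpaired point, it converts a Whitney tower into disjoint gropes with the same boundary. Each tree becomes a branch of genus one stages whose shape is that tree, rooted at the chosen leaf. There is only one unitrivalent tree of order $3$. Its middle vertex is adjacent to two trivalent vertices and to one leaf, and we choose this leaf. Each branch is then a punctured torus in a bottom stage with punctured tori attached to both of its basis curves. So the gropes have height $2$.
\end{proof}

The next result is the analogue for gropes of \cite[Theorem 8.9]{COT}. Similar tubing arguments are used for satellite knots in \cite{CT,Ho}.

\begin{prop}\label{prop:raise}
If a derivative $J$ of $K\subset S^3$ bounds disjoint gropes of height $h\geq2$ in $B^4$, then $K$ bounds a grope of height $h+1$.
\end{prop}

\begin{proof}
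Write $B^4=(S^3\times[0,1])\cup B'$, where $B'$ is a smaller ball with boundary $S^3\times\{1\}$. Let $G_i\subset B'$ be the grope bounded by $J_i\times\{1\}$, and let $S_i$ be its bottom stage. Take two parallel copies $G_i^\pm$ of $G_i$, with bottom stages $S_i^\pm$. Their boundaries are zero-framed push-offs of $J_i$. So we may take them to be the two edges of an annular neighborhood of $J_i$ in $\Sigma$. Let $\Sigma_0$ be the planar surface obtained by deleting these annuli from $\Sigma$, and set
$$
S=(K\times[0,1])\cup(\Sigma_0\times\{1\})\cup\bigcup_i(S_i^+\cup S_i^-).
$$
This is a connected oriented surface bounded by $K$, in which $S_i^+$ and $S_i^-$ have opposite orientations. The symplectic bases of the $S_i^\pm$ together form a symplectic basis of $S$. Thus $S$ and the higher stages of the $G_i^\pm$ form a grope $G$ of height $h$.

We claim that each tip of $G$ is null-homologous in $B^4-S$. Choose thin tubular neighborhoods $\nu(S_i)$ that contain $S_i^\pm$ and miss the tips, which is possible since $h\geq2$. The tips lie in the interior of $B'-\bigcup\nu(S_i)$. This set misses $S$, and its first homology is generated by the meridians of the $\nu(S_i)$. Each such meridian bounds a normal disk that meets $S$ in two points of opposite signs. It is therefore zero in $H_1(B^4-S)\cong\Z$, and the claim follows.

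Attach immersed disks, called caps, to the tips. Correct their framings by boundary twists \cite[Section 1.3]{FQ}. By finger moves on the caps, push down to $S$ all intersections among caps and all intersections of caps with the stages above $S$ \cite[Section 2.5]{FQ}. The caps are now framed and disjointly embedded. Their interiors meet $G$ only in points of $S$ that are not on its basis curves. By the claim, each cap meets $S$ algebraically zero times.

Pair the intersection points of each cap with $S$ so that paired points have opposite signs. The complement of the basis curves in $S$ is connected, so we can join the pairs by disjoint arcs in this complement. Add a thin tube to the cap along each arc. The tubes are mutually disjoint and miss $G$. They preserve orientability and do not change relative Euler numbers. The caps have thus become a new layer of framed surfaces, and we have a grope of height $h+1$.
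\end{proof}

\begin{thm}\label{thm:grope}
Every algebraically slice knot bounds a smoothly embedded, framed grope of height $3$ in $B^4$.
\end{thm}

\begin{proof}[Theorem~\ref{thm:deriv} implies Theorem~\ref{thm:grope}]
Let $K'$ be a knot concordant to $K$ with a derivative $J$ as in Theorem~\ref{thm:deriv}. By Proposition~\ref{prop:heighttwo}, $J$ bounds disjoint gropes of height $2$. By Proposition~\ref{prop:raise}, $K'$ bounds a grope of height $3$. Attach the concordance to its bottom stage.
\end{proof}

\begin{cor}\label{cor:filtration}
$\mathcal{G}_3=\mathcal{G}_{2.5}$, and $\mathcal{C}/\mathcal{G}_3$ is the algebraic concordance group. There are algebraically slice knots that bound no grope of height $3.5$.
\end{cor}

\begin{proof}
Discarding stages shows that $\mathcal{G}_3\subset\mathcal{G}_{2.5}$. By Theorems~\ref{thm:COT} and~\ref{thm:grope}, both groups consist of the algebraically slice knots. These form the kernel of Levine's surjection onto the algebraic concordance group. The last statement follows from Theorem~\ref{thm:COT} and the examples of \cite{CG}.
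\end{proof}

\section{Extensions of Lattices}\label{sec:extensions}

Example~\ref{ex:seven} shows that $\delta$ need not be surjective. In this section we show that any element of its cokernel dies in some extension.

\begin{prop}\label{prop:divisible}
Let $N$ be a lattice, $k\geq1$ and $x\in D_k(N)$. Then there is an extension $N\subset N'$ such that $x\in\delta D_k(N')$.
\end{prop}

For a monic polynomial $p\in\Z[z]$, let $E_p=\Hom_\Z(\Z[z]/(p),\Z)$. This is a lattice under $(z\phi)(a)=\phi(za)$. If $p$ divides the monic polynomial $p'$ then $\Z[z]/(p')\to\Z[z]/(p)$ splits over $\Z$, so $E_p\subset E_{p'}$ is an extension. Let $E$ be the union of all the $E_p$.

\begin{lem}\label{lem:division}
For every $r\geq1$, the operator $\delta$ is surjective on $E^{\otimes r}$.
\end{lem}

\begin{proof}
Let $R=\Z[z_1,\dots,z_r]$. Call an ideal $I\subset R$ \textbf{cofinite} if $R/I$ is finitely generated as an abelian group. This holds if and only if $I$ contains $p(z_1),\dots,p(z_r)$ for some monic $p$. Since
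$$
E_p^{\otimes r}=\Hom_\Z\big(R/(p(z_1),\dots,p(z_r)),\Z\big),
$$
we can identify $E^{\otimes r}$ with the group of additive maps $R\to\Z$ that vanish on some cofinite ideal. Then $(\delta\phi)(a)=\phi(fa)$, where
$$
f=z_1\cdots z_r-(z_1-1)\cdots(z_r-1).
$$
If $r=1$ then $f=1$, so suppose $r\geq2$. Write $R=A[w]$, where
$$
w=z_1,\qquad A=\Z[z_2-z_1,\dots,z_{r-1}-z_1,\,z_r].
$$
The products $\prod_{i<r}z_i$ and $\prod_{i<r}(z_i-1)$ are monic of degree $r-1$ in $w$. So the leading coefficient of $f$ is $z_r-(z_r-1)=1$, and we can divide by $f$ in $A[w]$. Let $Q(a)$ be the quotient obtained on dividing $a$ by $f$. The map $Q\colon R\to R$ is $A$-linear and $Q(fa)=a$.

Suppose $\phi$ vanishes on the cofinite ideal $I$, and put $\psi=\phi\circ Q$. Then $\psi(fa)=\phi(a)$ for all $a$. It remains to check that $\psi\in E^{\otimes r}$. Consider the ideal
$$
I'=(I\cap A)R+fI.
$$
We have $Q(I')\subset I$, so $\psi$ vanishes on $I'$. If $p$ is monic and $p(w)\in I$, then $I'$ contains $f\,p(w)$, which is monic in $w$. Hence $R/I'$ is a finitely generated module over $A/(I\cap A)$. The latter ring embeds in $R/I$, so it is finitely generated over $\Z$. Thus $I'$ is cofinite, and $\delta\psi=\phi$.
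\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:divisible}]
Let $n$ be the rank of $N$ and let $p$ be the characteristic polynomial of $z$. The map
$$
N\to\Hom_\Z(\Z[z]/(p),N)\cong E_p^{\oplus n},\qquad u\mapsto(a\mapsto au),
$$
is $\Z[z]$-linear, and evaluation at $1$ is an additive left inverse. So it is an extension. Put $U=E^{\oplus n}$. Each tensor power of $U$ is a direct sum of copies of the same tensor power of $E$. By Lemma~\ref{lem:division}, $\delta$ is surjective on it.

Let $D_k'(U)\subset D_k(U)$ be the subgroup generated by the elements $\eta(T)$. It is a quotient of a direct sum of copies of $U^{\otimes(k+2)}$, one for each unlabelled tree. By Lemma~\ref{lem:generators} and \eqref{eq:polar}, $D_k(U)/D_k'(U)$ is zero for $k$ odd. For $k$ even it is a quotient of $L_{k/2+1}(U)$, and hence of $U^{\otimes(k/2+1)}$. These quotient maps are natural in $U$, so they commute with $\delta$. Therefore $\delta$ is surjective on $D_k'(U)$ and on $D_k(U)/D'_k(U)$, and hence on $D_k(U)$.

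So $x=\delta y$ in $D_k(U)$. Since $D_k$ commutes with direct limits, $y$ is defined and this equation holds in $D_k(N')$, where $N'=E_{p'}^{\oplus n}$ for some monic multiple $p'$ of $p$.
\end{proof}

\begin{ex}\label{ex:sevenagain}
We return to Example~\ref{ex:seven}. Setting $z_1=z_2=w$ and $z_3=2$ gives $f=w^2+2w-1$. Let $p=(w-2)f$, and let $N'=E_p\oplus E_p\oplus\Z m_3$. We identify $m_1$ and $m_2$ with evaluation at $2$ in the two copies of $E_p$. Let $\psi\in E_p\otimes E_p$ send $a\otimes b$ to the coefficient of $w^2$ in the remainder of $ab$ modulo $p$. Then
$$
\delta(\psi\wedge m_3)=m_1\wedge m_2\wedge m_3.
$$
Thus the residue modulo $7$ disappears in an extension of rank $7$, whose new eigenvalues are $-1\pm\sqrt2$.
\end{ex}

\section{Antiderivatives and Concordance}\label{sec:antiderivatives}

An antiderivative of a link is formed in \cite[Section 9]{CHL} by attaching dual bands to untwisted annuli. Applying this to a trivial link, and letting the dual bands link a given Seifert surface, we can realize any extension by a concordance.

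\begin{prop}\label{prop:antiderivative}
Let $J$ be a derivative of $K\subset Y$ with lattice $N$, and let $N\subset N'$ be an extension. Then $K$ is concordant in $Y\times[0,1]$ to a knot $K'$ with a derivative $J'$ such that
\begin{itemize}
\item[1)] $J'$ is the split union of $J$ and a trivial link, and
\item[2)] the lattice of $J'$ is $N'$, with the meridians of $J$ spanning $N$.
\end{itemize}
In particular, if $\mu_k(J)$ is defined then so is $\mu_k(J')$, and it is the image of $\mu_k(J)$ in $D_k(N')$.
\end{prop}

\begin{proof}
Extend the meridian basis of $N$ to a basis $m_1,\dots,m_{g+s}$ of $N'$. In a ball disjoint from $\Sigma$ choose a trivial link $\{J_{g+1},\dots,J_{g+s}\}$, and choose untwisted annuli $A_{g+1},\dots,A_{g+s}$ with these cores. Let $J'=\{J_1,\dots,J_{g+s}\}$. We identify $H_1(Y-J')$ with the abelian group $N'$ by means of the meridians.

For each $i>g$ attach a band to $A_i$, joining its two boundary circles, to form a punctured torus. The bands are to be disjoint from one another, and to meet $\Sigma\cup\bigcup A_l$ only at their ends. Let $c_i$ be a curve on this torus that runs once over the band. Orient it so that $[c_i^+]-[c_i^-]=m_i$ in $H_1(Y-J')$.

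The components of $J'$ form a basis of a summand of $H_1(\Sigma\cup\bigcup A_l)$. By Alexander duality, the map
$$
H_1\big(Y-(\Sigma\cup\textstyle\bigcup A_l)\big)\to H_1(Y-J')
$$
is onto. So by rerouting the band we can give $[c_i^+]$ any value, and we arrange that $[c_i^+]=zm_i$. Finally join each punctured torus to $\Sigma$ by one further band. Call the resulting surface $\Sigma'$ and its boundary $K'$.

The Seifert form vanishes on the span of the components of $J'$, so $J'$ is a derivative of $K'$, and 1) holds. Curves on $\Sigma$ do not link the new components, so $j_\pm$ are unchanged on $H_1(\Sigma)$. Together with $j(c_i)=m_i$ and $j_+(c_i)=zm_i$, this gives 2).

Cutting the $2s$ bands changes $K'$, by $2s$ saddle moves, into the split union of $K$ and the trivial link $\bigcup\partial A_i$. Cap off this trivial link with $2s$ disks. The result is a connected oriented cobordism from $K'$ to $K$ of Euler characteristic zero, which is an annulus. The last assertion follows from 1).
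\end{proof}

\section{Changing the Derivative}\label{sec:changing}

We now show how elements in the image of $\delta$ can be added to the Milnor invariants of a derivative, and then prove Theorem~\ref{thm:deriv}. The idea of making opposite modifications on the two sides of a Seifert surface comes from Cochran and Davis \cite{CD1,CD2}. It was applied to string links in \cite{DMOP}.

\subsection{The effect on Milnor invariants}\

Let $J\subset\Sigma\subset Y$ be a derivative and let $C$ be a homology cylinder over $\Sigma$. Choose a product neighborhood $\Sigma\times[-2,2]$ with $\Sigma=\Sigma\times\{0\}$. Replace $\Sigma\times[1,2]$ by $C$, and replace $\Sigma\times[-2,-1]$ by the mirror image $\overline C$ of $C$ under reflection in $\Sigma\times\{0\}$. This gives a homology sphere $Y^C$ that contains copies $K^C$ and $J^C$ of $K$ and $J$. Such a replacement preserves the linking numbers of curves outside the replaced pieces. So $J^C$ is a derivative of $K^C$, with the same lattice and the same maps $j_\pm$.

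Suppose $C$ is the mapping cylinder of a diffeomorphism $\varphi$ in the Torelli group. Then the two ends of $\Sigma\times[-1,1]$ are both reglued by $\varphi$. Applying $\varphi\times\mathrm{id}$ to this piece, we obtain a diffeomorphism
\begin{equation}\label{eq:reglue}
(Y^C,K^C,J^C)\cong(Y,K,\varphi(J)).
\end{equation}
In this case, therefore, the knot does not change.

\begin{prop}\label{prop:change}
Suppose that the Milnor invariants of $J$ of length at most $k+1$ vanish, and that $C$ has depth $k$. Then these invariants also vanish for $J^C$, and
$$
\mu_k(J^C)=\mu_k(J)+\epsilon\,\delta\big(j_*\tau_k(C)\big),
$$
where $\epsilon=\pm1$ depends only on $k$ and on conventions.
\end{prop}

\begin{proof}
Let $B$ be a $K(F/F_{k+1},1)$, and let $\alpha\colon M_J\to B$ be the map given by the meridians. Its restrictions to $\Sigma\times[1,2]$ and $\Sigma\times[-2,-1]$ induce homomorphisms
$$
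\alpha_\pm\colon\pi/\pi_{k+1}\to F/F_{k+1}
$$
whose abelianizations are $j_\pm$. Since $C$ has depth $k$, its two ends induce the same isomorphism $\pi/\pi_{k+1}\cong\pi_1(C)/\pi_1(C)_{k+1}$. Thus $\alpha_+$ defines a homomorphism on $\pi_1(C)$ that agrees with $\alpha$ on $\pi_1(\partial C)$. As $B$ is aspherical, $\alpha|_{\partial C}$ extends over $C$. In the same way it extends over $\overline C$. We obtain a map $\alpha'\colon M_{J^C}\to B$ that agrees with $\alpha$ outside the two pieces.

Consider the composition
$$
F/F_{k+1}\to\pi_1(M_{J^C})/\pi_1(M_{J^C})_{k+1}\xrightarrow{\ \alpha'\ }F/F_{k+1},
$$
where the first map is given by meridians. The first map is onto, since it is onto on abelianizations. The composition is the identity on $N$, so it is onto. It is therefore an automorphism, because finitely generated nilpotent groups are Hopfian. Hence the first map is an isomorphism, and the Milnor invariants of $J^C$ of length at most $k+1$ vanish. By \eqref{eq:natural}, we may use $\alpha'$ to compute $\theta(M_{J^C})$.

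The difference of the cycles $\alpha'(M_{J^C})$ and $\alpha(M_J)$ is the sum of the images of $C\cup-(\Sigma\times[1,2])=X_C$ and $\overline C\cup-(\Sigma\times[-2,-1])=-X_C$. These map to $B$ through $\alpha_+$ and $\alpha_-$ respectively. Capping with $e$, and using \eqref{eq:natural} and \eqref{eq:z}, we get
$$
\theta(M_{J^C})-\theta(M_J)=(j_+)_*\theta(X_C)-(j_-)_*\theta(X_C)=\delta\big(j_*\theta(X_C)\big).
$$
Now apply \eqref{eq:theta}.
\end{proof}

To use this with $k=2$ and without leaving $S^3$, we need enough separating curves.

\begin{lem}\label{lem:curves}
For every non-zero $\omega\in\bigwedge^2N$ there is a separating curve $\gamma\subset\Sigma$ with $j_*\tau_2(T_\gamma)=\pm\langle\omega\rangle$.
\end{lem}

\begin{proof}
By the normal form for alternating integer matrices, $N$ has a basis $e_1,\dots,e_g$ in which $\omega=\sum_{i=1}^rd_i\,e_{2i-1}\wedge e_{2i}$. Choose a symplectic basis $\{a_l,b_l\}$ of $H$ with $a_l\in\m$, $j(b_l)=e_l$ and $b_l\cdot a_l=1$. For $1\leq i\leq r$ put
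$$
x_i=b_{2i-1},\qquad y_i=a_{2i-1}+d_ib_{2i}.
$$
Then $x_i\cdot x_l=y_i\cdot y_l=0$, while $x_i\cdot y_l$ is $1$ if $i=l$ and $0$ otherwise. So these classes form part of a symplectic basis of $H$. The mapping class group maps onto the symplectic group, so they are a symplectic basis of a subsurface with one boundary circle $\gamma$. Since $j_*(\sum x_i\wedge y_i)=\omega$, the result follows from (J2).
\end{proof}

\subsection{The effect on Arf invariants}\

Now let $Y=S^3$. For each $r$ define quadratic refinements of the intersection form of $\Sigma$ by
$$
q_r^\pm(v)=\lk(v,v^+)+\lk(v^\pm,J_r)\pmod 2.
$$
They depend on $J_r$ only through its class in $H$, and they vanish on $\m$.

\begin{lem}\label{lem:arf}
Suppose $\gamma$ bounds a genus one subsurface $P\subset\Sigma$ with symplectic basis $x,y$. Then for $\varphi=T_\gamma$ and for $\varphi=T_\gamma^{-1}$,
$$
\Arf(\varphi(J_r))-\Arf(J_r)=q_r^+(x)q_r^+(y)+q_r^-(x)q_r^-(y).
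$$
\end{lem}

\begin{proof}
Recall that $\pm1$ surgery on a knot in a homology sphere changes the Rochlin invariant by the Arf invariant of the knot \cite{GA}. Let $Z$ and $Z'$ be the results of $+1$ surgery on $J_r$ and on $\varphi(J_r)$. We must compute the difference of their Rochlin invariants.

Regluing by a Dehn twist is surgery on the twisting curve, with coefficient $\pm1$ relative to the surface framing. So by \eqref{eq:reglue}, $Z'$ is obtained from $Z$ by such surgeries on the curves $\gamma\times\{\pm1\}$. These curves bound the disjoint surfaces $P\times\{\pm1\}$ in $Z$. Hence their surface framings are their zero framings, and surgery on one does not change the Seifert form of the other. In $Z$, the self-linking of a class $v$ on $P\times\{\pm1\}$ is
$$
\lk(v,v^+)-\lk(v^\pm,J_r)^2\equiv q_r^\pm(v)\pmod2.
$$
The Arf invariants of the two curves are therefore $q_r^\pm(x)q_r^\pm(y)$.
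\end{proof}

\begin{cor}\label{cor:arf}
Suppose that $g\geq2$ and that the Milnor invariants of $J$ of length at most $4$ vanish. For each $i$ there is a derivative on $\Sigma$ for which they still vanish, whose $i$-th component has the opposite Arf invariant to $J_i$, and whose other components have the same Arf invariants as those of $J$.
\end{cor}

\begin{proof}
Choose a symplectic basis $\{a_r,b_r\}$ with $a_r=[J_r]$ and $b_r\cdot a_r=1$. Choose $l\neq i$ and put
$$
x=b_l,\qquad x'=b_l+a_l,\qquad y=b_i+a_l.
$$
Then $x\cdot y=x'\cdot y=1$. Let $\gamma$ and $\gamma'$ bound genus one subsurfaces with bases $x,y$ and $x',y$. Apply $T_\gamma$ and then $T_{\gamma'}^{-1}$ to $J$. Since $j(x)=j(x')$, the two changes in $\mu_2$ cancel, by (J2) and Proposition~\ref{prop:change}.

On the other hand, $q_r^\pm(x')=q_r^\pm(x)+q_r^\pm(a_l)+b_l\cdot a_l=q_r^\pm(x)+1$. By Lemma~\ref{lem:arf}, the total change in the Arf invariant of the $r$-th component is
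$$
q_r^+(y)+q_r^-(y)\equiv y\cdot a_r\pmod2.
$$
This is $1$ if $r=i$ and $0$ otherwise.
\end{proof}

\subsection{Removing the obstructions}\

\begin{proof}[Proof of Theorem~\ref{thm:deriv}]
Let $J$ be any derivative of $K$. We change $K$ twice, each time by a concordance, and we keep the notation $K,\Sigma,J,N$ throughout.

The linking numbers of $J$ vanish, so $\mu_1(J)$ is defined. By Proposition~\ref{prop:divisible} it lies in the image of $\delta$ in some extension of $N$. By adding a direct summand we may assume that this extension has rank at least $3$. Realize it by Proposition~\ref{prop:antiderivative}. We now have $g\geq3$ and $\mu_1(J)=\delta u$ for some $u\in D_1(N)$. The map $j\colon H\to N$ is a split surjection, so $j_*$ is onto. By (J1) there is $\varphi$ in the Torelli group with $j_*\tau_1(\varphi)=-\epsilon u$. By \eqref{eq:reglue} and Proposition~\ref{prop:change}, $\mu_1(\varphi(J))=0$. Replace $J$ by $\varphi(J)$.

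Now $\mu_2(J)$ is defined. Applying Propositions~\ref{prop:divisible} and~\ref{prop:antiderivative} again, we may assume that $\mu_2(J)=\delta u'$ for some $u'\in D_2(N)$. By Lemma~\ref{lem:generators} and \eqref{eq:polar}, $u'$ is a finite sum of terms $\pm\langle\omega\rangle$. For each term, Lemma~\ref{lem:curves} provides a twist $T_\gamma^{\pm1}$ that subtracts the image of that term under $\delta$ from $\mu_2$. These twists have depth $2$. So by Proposition~\ref{prop:change} they keep $\mu_1$ equal to zero, and they may be applied one after another. The result is a derivative whose Milnor invariants of length at most $4$ all vanish.

Finally apply Corollary~\ref{cor:arf} to each component with non-zero Arf invariant.
\end{proof}

\section{Extension of Results: Milnor Invariants of Any Length}\label{sec:all}

The restriction to length $4$ in Theorem~\ref{thm:deriv} came only from our supply of diffeomorphisms. Propositions~\ref{prop:divisible}, \ref{prop:antiderivative} and~\ref{prop:change} hold for every $k$ and in every homology sphere. For a general homology cylinder we have the following substitute for \eqref{eq:reglue}. It is a version of \cite[Proposition 5.3]{CD2}.

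\begin{lem}\label{lem:homconc}
For any homology cylinder $C$, the knots $K^C\subset Y^C$ and $K\subset Y$ are homology concordant.
\end{lem}

\begin{proof}
Let $V=\Sigma\times[-2,2]$, and let $V^C=\overline C\cup(\Sigma\times[-1,1])\cup C$ be the piece that replaces it. Let $\Sigma_{\rm in}$ be the end of $C$ that is glued to $\Sigma\times\{1\}$, and let $\Sigma_{\rm out}$ be the other end. The boundary of $C\times[0,1]$ contains
$$
(C\times\{0,1\})\cup(\Sigma_{\rm in}\times[0,1])\cong V^C\qquad\text{and}\qquad\Sigma_{\rm out}\times[0,1]\cong V.
$$
Both inclusions are homology equivalences. After adjusting corners, $C\times[0,1]$ is therefore a homology cobordism from $V^C$ to $V$ relative to the boundary. Glue it to $(Y-\operatorname{int}V)\times[0,1]$. Since $K\subset\partial V$, the resulting homology cobordism contains the annulus $K\times[0,1]$.
\end{proof}

\begin{thm}[Extension of Theorem~\ref{thm:deriv}]\label{thm:all}
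For every $n$, every algebraically slice knot is homology concordant to a knot in a homology sphere that has a derivative whose Milnor invariants of length at most $n$ vanish.
\end{thm}

\begin{proof}
Every derivative has vanishing invariants of length $2$. Suppose inductively that $J$ has vanishing invariants of length at most $k+1$. By Propositions~\ref{prop:divisible} and~\ref{prop:antiderivative} we may assume, after a concordance, that $\mu_k(J)=\delta u$. Since $j_*$ is onto, (J3) provides $C$ of depth $k$ with $j_*\tau_k(C)=-\epsilon u$. By Proposition~\ref{prop:change}, $J^C$ has vanishing invariants of length at most $k+2$. By Lemma~\ref{lem:homconc}, $K^C$ is homology concordant to $K$.
\end{proof}

\textbf{Open Problem}: For $n\geq5$, can the knot in Theorem~\ref{thm:all} be chosen in $S^3$, and concordant to $K$ in $S^3\times[0,1]$?

\end{document}
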